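# The Bellon–Viallet conjecture for Laurent, polynomial and singularity-confining maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic zero, the dynamical degree of a rational map of $d$-space with the Laurent property is the spectral radius of a $d\times d$ integer matrix. For polynomial maps it is a weak Perron number of degree at most $d$, and for polynomial automorphisms of degree at most $d-1$. This settles the Blanc–van Santen and Dang–Favre conjectures for the first dynamical degree. We also lift every birational map that confines singularities to a Laurent map with the same entropy. For all these maps the algebraic entropy is the logarithm of an algebraic integer, and its vanishing is decidable.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic zero, and let $f$ be a dominant rational self-map of $k^d$. Its first dynamical degree is
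$$\lambda(f)=\lim_{n\to\infty}(\deg f^n)^{1/n},$$
where degrees are taken on $\mathbb P^d$. The algebraic entropy is $\log\lambda(f)$, and its vanishing is the standard test for discrete integrability.

The map $f$ has the **Laurent property** if all components of all iterates $f^n$, $n\ge0$, are Laurent polynomials. Examples are polynomial maps, monomial maps, the Somos-4 recurrence and all cluster maps [FZ].

Kanki, Mada, Mase and Tokihiro [KMMT] proposed the Laurent property and co-primeness as algebraic forms of singularity confinement. They closed by asking how these properties relate to algebraic entropy. Confinement does not force the entropy to vanish [HV]. We show that it does force a strong arithmetic constraint.

### Previous results

Bellon and Viallet [BV] conjectured that $\lambda(f)$ is always an algebraic integer. This holds for birational maps of surfaces [DiF]. It also holds for monomial maps, where $\lambda(f)$ is the spectral radius of the exponent matrix [HP]. It is false in general: $\lambda(f)$ can be transcendental [BDJ], even for birational maps in dimension three [BDJK]. For cluster maps, the entropy has been studied in special families and under a sign-stability hypothesis [FH, IK].

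A *weak Perron number* is a real algebraic integer $\lambda\ge1$ all of whose conjugates have modulus at most $\lambda$. Following Blanc and van Santen [BvS], Dang and Favre [DF, Conjectures 1 and 2] conjectured that dynamical degrees of polynomial maps are weak Perron numbers of degree at most $d$, and of degree at most $d-1$ for automorphisms. Both statements are known for $d=2$ [FM, FJ].

In higher dimension, Dang and Favre proved that $\lambda(f)$ is an algebraic *number* of degree at most $d$ when $f$ is proper and $\lambda(f)^2>\lambda_2(f)$, where $\lambda_2$ is the second dynamical degree. Abboud and Xie [AX] recently removed properness and treated other affine varieties. They still assume $\lambda^2>\lambda_2$ and do not obtain integrality.

### New results

**Theorem 1.** If $f$ has the Laurent property, then $\lambda(f)$ is the spectral radius of a $d\times d$ integer matrix. In particular, it is a weak Perron number.

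This is sharp. In each dimension, Laurent maps have exactly the same dynamical degrees as monomial maps.

**Theorem 2.** If $f$ is a dominant polynomial map of $k^d$, then $\lambda(f)$ is a weak Perron number of degree at most $d$. If $f$ is an automorphism and $d\ge2$, the degree is at most $d-1$.

Every weak Perron number is realised by a polynomial automorphism in some dimension [BvS]. So the first dynamical degrees of polynomial automorphisms are exactly the weak Perron numbers.

Now let $f$ be birational, and put $T=(k^*)^d$. We say that $f$ **confines singularities** if, for each irreducible hypersurface $V\subset T$, some $f^n$ with $n\ge1$ maps $V$ birationally onto a hypersurface of $T$. Let $n(V)$ be the least such $n$. It equals $1$ for all but finitely many $V$, and we put
$$\ell(f)=\sum_V\,(n(V)-1).$$

Following [KMMT], we call $f$ **co-prime** if there is $N$ such that, for $|m-n|\ge N$, the reduced numerators and denominators of the components of $f^m$ share no non-monomial irreducible factor with those of $f^n$.

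**Theorem 3.** Let $f$ be birational.

1. If $f$ confines singularities, it is the quotient, by a monomial map, of a birational Laurent map $\hat f$ in dimension at most $d+\ell(f)$, with $\lambda(\hat f)=\lambda(f)$. Hence $\lambda(f)$ is a weak Perron number.
2. Suppose $f$ preserves a form $x^c\,dx_1\wedge\dots\wedge dx_d$, with $c\in\mathbb Z^d$, up to a constant. If $f$ is co-prime, then it confines singularities.
3. If $f$ confines singularities and no $V$ with $n(V)>1$ is periodic, then $f$ is co-prime.

Part 1 proves the "Laurentification" conjecture of [HHKQ] for this notion of confinement. Part 2 applies to all recurrences $x_{n+d}x_n=G(x_{n+1},\dots,x_{n+d-1})$ and $x_{n+d}+x_n=G(x_{n+1},\dots,x_{n+d-1})$ with $G$ a nonzero rational function.

**Corollary 4.** In fixed dimension, Laurent maps have only finitely many entropies below any bound. In particular, positive entropies are bounded away from zero. There is an algorithm which, given a map over $\mathbb Q$ known to be Laurent or to confine singularities, computes $\lambda(f)$ exactly and so decides whether the entropy vanishes.

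### Method

We study the valuations along which the iterates grow at the maximal rate. The Laurent property makes this space either contractible or a homotopy sphere (§3).

If $f$ kills its reduced homology, the Lefschetz fixed point theorem produces an eigenvaluation and proves integrality (§4). A quantitative deformation of this valuation then bounds the conjugates (§5). If $f$ does not kill the reduced homology, we show that its fastest part has a rigid toric structure (§6).

Eigenvaluations were introduced by Favre and Jonsson [FJ]. We also use Berkovich's retraction of a torus [B], Temkin's description of log discrepancies [Te], and approximation by multiplier ideals [DEL].

## 2. Valuations

Put $S=k[x_1^{\pm1},\dots,x_d^{\pm1}]$, $K=\operatorname{Frac}S$, and $\sigma\varphi=\varphi\circ f$. For $P\in S\setminus0$, let $\deg P$ be the largest $\ell^1$-norm of an exponent of $P$. Constants $C$ may change from line to line.

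Let $\mathcal V$ be the space of valuations $v:K^*\to\mathbb R$ trivial on $k$, with the topology of pointwise convergence. The map $f_*v=v\circ\sigma$ is continuous. Put $\Gamma_v=v(K^*)$ and $\operatorname{trop}v=(v(x_1),\dots,v(x_d))$.

We identify $a\in\mathbb R^d$ with the monomial valuation $v_a(\sum c_mx^m)=\min_{c_m\ne0}\langle a,m\rangle$. Then $v\ge v_{\operatorname{trop}v}$ on $S$.

Write $\operatorname{in}_v\varphi$ for the initial form of $\varphi$ in the graded domain $\operatorname{gr}_vK=\bigoplus_\gamma\{v\ge\gamma\}/\{v>\gamma\}$. We say that $v$ is *monomial in* $y_1,\dots,y_p$ if their initial forms are algebraically independent over $k$. Equivalently, the value of a polynomial in the $y_i$ is always the least value of its terms. The $y_i$ are then algebraically independent, so $\operatorname{trdeg}_k\operatorname{gr}_vK\le d$. In particular, $\Gamma_v$ has rank at most $d$.

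### Skeleta

Let $\Psi\subset K^*$ be finite. A *model adapted to $\Psi$* is a smooth projective variety $Y$ with a birational morphism to $\mathbb P^d$ and a reduced simple normal crossing divisor $D$. We require that $Y\setminus D$ map isomorphically onto an open subset of $T$ on which all elements of $\Psi$ are units. Such models exist by resolution of singularities.

The valuations that are monomial in local equations of $D$, at generic points of its strata, form a finite complex $\Sigma\subset\mathcal V$ of simplicial cones. The coordinates on a cone are the weights of those local equations. There is a continuous homogeneous retraction $r_Y:\mathcal V\to\Sigma$ that preserves the values of the components of $D$. We use the following standard facts [JM, §§3–4].

- **(S1)** We have $r_Yw=w$ on $\Psi$ and $r_Yw\le w$ on $S$.
- **(S2)** For $P\in S\setminus0$, the function $v\mapsto v(P)$ is a minimum of linear forms on each cone.
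- **(S3)** For $v\in\Sigma$, the group $\Gamma_v$ is generated by the weights of $v$. Hence $\Gamma_{r_Yw}\subset\Gamma_w$ for all $w\in\mathcal V$.

### Log discrepancy

For a transcendence basis $\varphi=(\varphi_1,\dots,\varphi_d)$ of $K$, write $d\log\varphi=\bigwedge_i d\varphi_i/\varphi_i$. Put $\omega=d\log x$ and $J=f^*\omega/\omega\in K^*$. Define
$$A(v)=\sup_\varphi\, v(\omega/d\log\varphi)\in[0,\infty],\qquad \|v\|=A(v)+\max_i|v(x_i)|.$$
The function $A$ is homogeneous and lower semicontinuous.

**Lemma 5.**

1. $A(f_*v)\le A(v)+v(J)$, with equality if $f$ is birational.
2. On any model, $A(w)\ge w(\operatorname{div}_Y\omega+D)$, with equality for $w\in\Sigma$. Thus $A$ is finite on $\Sigma$, and $A(r_Yw)\le A(w)$.
3. If $A(v)<\infty$, then $|v(P)|\le2d\,\|v\|\deg P$ for all $P\in S\setminus0$.

*Proof.* (1) Use $\sigma(\omega/d\log\varphi)=J\,\omega/d\log(\sigma\varphi)$. If $f$ is birational, $\sigma\varphi$ runs through all transcendence bases.

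(2) At the centre of $w$, choose étale coordinates $y_1,\dots,y_d$ consisting of local equations for the components of $D$ and of units. Then $\omega/d\log y$ is a local equation of $\operatorname{div}_Y\omega+D$. This gives the inequality.

If $w\in\Sigma$, the derivations $y_j\,\partial/\partial y_j$ preserve the monomial ideals defining $w$, so they do not decrease $w$. Hence $w(d\log\varphi/d\log y)\ge0$ for every $\varphi$, which gives equality. Finally, $\operatorname{div}_Y\omega+D$ is supported on $D$, so it has the same value at $w$ and at $r_Yw$.

(3) Put $\partial_i=x_i\,\partial/\partial x_i$. Replacing $x_i$ by $Q$ in the tuple $x$ shows that $v(\partial_iQ)\ge v(Q)-A(v)$. A nonzero multiple of any monomial $x^m$ of $P$ is obtained from $P$ by applying at most $2d\deg P$ operators of the form $\partial_i-c$. Therefore
$$v(P)\le v(x^m)+2d\,A(v)\deg P.$$
The lower bound follows from $v\ge v_{\operatorname{trop}v}$. ∎

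## 3. Fast valuations

In §§3–6, $f$ has the Laurent property and $\lambda=\lambda(f)>1$.

Put $\delta_n=\max_i\deg\sigma^nx_i$. Up to constant factors this equals $\deg f^n$. Submultiplicativity of degrees gives
$$C^{-1}\lambda^n\le\delta_n\le\lambda^ne^{o(n)},\qquad\delta_{n+1}\le C\delta_n.$$
The ring $R=k[\sigma^nx_i:n\ge0,\ 1\le i\le d]$ is $\sigma$-stable, and $k[x]\subset R\subset S$. For $\theta\in R\setminus0$,
$$\deg\sigma^n\theta\le C_\theta\,\delta_n.\tag{1}$$

Define
$$L_n(v)=\max\{0,-v(\sigma^nx_1),\dots,-v(\sigma^nx_d)\}.$$
Since $\sigma^nx_i\in S$, the function $L_n$ is sublinear on $\mathbb R^d$ and on each cone of each skeleton. Moreover,
$$L_n(f_*v)=L_{n+1}(v),\qquad L_n(v)\le L_n(w)\ \text{ whenever } w\le v\text{ on }S.\tag{2}$$
For $a\in\mathbb R^d$ and the standard basis $e_i$,
$$L_n(a)\le\delta_n|a|,\qquad\delta_n\le\sum_i\bigl(L_n(e_i)+L_n(-e_i)\bigr).\tag{3}$$

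Call $v$ **slow** if $\limsup L_n(v)^{1/n}<\lambda$, and **fast** otherwise. Let $\Omega\subset\mathcal V$ be the subspace of fast valuations. By (2), it is preserved by $f_*$, by $\operatorname{trop}$ and by every $r_Y$.

Let $E\subset\mathbb R^d$ be the set of slow monomial valuations. It is a convex cone, not necessarily closed. By (3), $E\ne\mathbb R^d$.

**Lemma 6.** The space $\Omega$ deformation retracts onto $\mathbb R^d\setminus E$ by the map $\operatorname{trop}$. If $E$ is not a linear subspace, then $\Omega$ is contractible.

*Proof.* For $P\in k[x]$, write $P(x_1(1+z_1),\dots,x_d(1+z_d))=\sum_\alpha P_\alpha z^\alpha$. For $s\in[0,\infty)$ put
$$v^s(P)=\min_\alpha\bigl(v(P_\alpha)+s|\alpha|\bigr),$$
and put $v^\infty=v$. By Gauss's lemma, $v^s$ extends to a valuation of $K$. It depends continuously on $(v,s)\in\mathcal V\times[0,\infty]$.

The $P_\alpha$ span the same space as the monomials of $P$. Hence $v^0=v_{\operatorname{trop}v}$, and $v_a^s=v_a$ for all $s$. Also $v^s(x_i)=v(x_i)$ and $v^s\le v$ on $k[x]$, so $v^s\le v$ on $S$. By (2), the homotopy preserves $\Omega$.

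If $E$ is not linear, choose $c\in E$ with $-c\notin E$. For $t<1$, the relation $(1-t)a-tc\in E$ implies $a\in E$. So $\mathbb R^d\setminus E$ is star-shaped about $-c$. ∎

We distinguish two cases.

- **Case A:** $f_*$ acts as zero on the reduced singular homology $\widetilde H_*(\Omega,\mathbb Q)$.
- **Case B:** it does not.

Polynomial maps fall under Case A, because $(1,\dots,1)$ is slow and its negative is fast.

## 4. Case A: an eigenvaluation, and integrality

**Lemma 7.** In Case A, for every model there are $v\in\Sigma\setminus0$ and $\mu\ge\lambda$ with $r_Y(f_*v)=\mu v$.

*Proof.* Put $g=r_Yf_*$. For $v\in\Sigma$, let $|v|$ be the sum of its weights. Then $\Delta=\{|v|=1\}$ is a compact polyhedron.

Triangulate $\Delta$ linearly with mesh less than $\varepsilon$. In the relative interior of each simplex $s$ choose a point $b_s$, taking it to be slow whenever that is possible. Form the derived subdivision with vertices $b_s$. Let $Z$ be the union of those of its simplices whose vertices are all fast.

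We claim that $Z\subset\Omega$. Consider a simplex $[b_{s_0},\dots,b_{s_j}]$ of $Z$, where $s_0\subset\dots\subset s_j$. Its relative interior lies in that of $s_j$. The latter contains no slow point, because $b_{s_j}$ is fast. This proves the claim.

Write each $w\in\Sigma$ as $w'+w''$, by separating the fast from the slow vertices in its barycentric expression. Both parts depend continuously on $w$, and $w''$ is slow by sublinearity. So $w'\ne0$ when $w$ is fast. We obtain a continuous map
$$p:\Omega\to Z,\qquad p(w)=\frac{(r_Yw)'}{|(r_Yw)'|}.$$
In particular, $Z$ is nonempty.

The map $p\circ f_*:Z\to Z$ is zero on reduced homology, so its Lefschetz number is $1$. It therefore has a fixed point $v$. This means that $gv=\mu v+z$ within one cone, with $\mu>0$ and $z$ slow. By (2),
$$L_{n+1}(v)\le L_n(gv)\le\mu L_n(v)+L_n(z).$$
If $\mu<\lambda$, this makes $v$ slow. Hence $|gv|\ge\mu\ge\lambda$.

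The points $v$ and $gv/|gv|$ lie in a common simplex. Now let $\varepsilon\to0$, and use the compactness of $\Delta$ and the continuity of $g$. ∎

**Proposition 8.** In Case A the following hold.

1. There is a finite set $\Psi_0$ such that $\mu=\lambda$ in Lemma 7 for every model adapted to $\Psi_0$.
2. $\lambda$ is an algebraic integer of degree at most $d$.
3. There is a nontrivial $v\in\mathcal V$ with $A(v)<\infty$ and $f_*v=\lambda v$.

*Proof.* Take a model adapted to $\Psi$, and take $v,\mu$ as in Lemma 7. By Lemma 5, $0<\|v\|<\infty$. Rescale so that $\|v\|=1$. By (S1) and Lemma 5,
$$v(\sigma\psi)=\mu\,v(\psi)\quad(\psi\in\Psi),\qquad\mu A(v)\le A(v)+v(J).\tag{4}$$
Put $\Phi=\{x_1,\dots,x_d,J\}$. Since $A(v)\le|v(J)|/(\lambda-1)$, we get
$$\max_{\psi\in\Phi}|v(\psi)|\ge1-\lambda^{-1}.\tag{5}$$

(1) For each $\psi\in\Phi$, fix a nonzero polynomial relation over $k$ among the $d+1$ elements $\psi,\sigma\psi,\dots,\sigma^d\psi$.

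Suppose that $\Psi\supset\bigcup_{j<m}\sigma^j\Phi$ with $m\ge d$, and take $\psi$ attaining the maximum in (5). Then $v(\sigma^j\psi)=\mu^jv(\psi)$ for $j\le m$. Two distinct monomials of the fixed relation must have the same value. If their exponent vectors are $a$ and $a'$, then
$$\sum_{j=0}^d(a_j-a'_j)\mu^j=0.$$
So $\mu$ lies in a finite set that depends only on $f$.

On the other hand, Lemma 5(3) and (1), applied to a polynomial numerator and denominator of $\psi$, give $|v(\sigma^m\psi)|\le C\delta_m$. Thus
$$\lambda\le\mu\le(C\delta_m)^{1/m},$$
with $C$ independent of $m$ and of the model. For large $m$ this forces $\mu=\lambda$.

(2) For such a model, (S3) gives
$$\lambda\Gamma_v=\Gamma_{r_Yf_*v}\subset\Gamma_{f_*v}\subset\Gamma_v.$$
The group $\Gamma_v$ is nonzero and finitely generated, of rank at most $d$. So $\lambda$ is an eigenvalue of an integer matrix of size at most $d$.

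(3) Choose a normalised $v_\Psi$ as above for every finite $\Psi\supset\Psi_0$. By Lemma 5(3), this net is pointwise bounded, so it has a cluster point $v\in\mathcal V$. By (4), $f_*v=\lambda v$. By (5), $v$ is nontrivial. By semicontinuity, $A(v)\le1$. ∎

## 5. Case A: the conjugates of $\lambda$

The eigenvaluation need not lie on any skeleton. The next lemma shows that it can nevertheless be deformed, with a one-sided Hölder estimate.

**Lemma 9.** Suppose that $A(v)<\infty$ and that $v$ is monomial in $y_1,\dots,y_p\in k[x]$. There is a constant $C$ with the following property. For every integer $N\ge1$ and every $t\in\mathbb R^p$ with $|t|\le C^{-1}N^{-d-1}$, there is $w\in\mathcal V$, monomial in $y$, such that
$$w(y_i)=v(y_i)+t_i,\qquad w(P)\ge v(P)-\frac CN\deg P\quad(P\in S\setminus0).$$

*Proof.* **Step 1: we achieve $w(P)\ge v(P)-1/N$ whenever $\deg P\le N$.**

Choose a basis $P_1=1,P_2,\dots,P_s$ of the Laurent polynomials of degree at most $N$ such that $v(\sum c_iP_i)=\min_{c_i\ne0}v(P_i)$. It suffices to obtain the inequality for the $P_i$.

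Put $e=d-p$. Introduce indeterminates $\eta_{ji}$ for $0\le j\le e$ and $1\le i\le s$, and set
$$Q_j=\sum_i\eta_{ji}P_i,\qquad F=k(y,\eta).$$
The elements $Q_1,\dots,Q_e$ are algebraically independent over $F$. Indeed, the Jacobian of $(y,Q_1,\dots,Q_e)$ is nonzero, as one sees by specialising the $Q_j$ to suitable coordinates.

So $Q=(Q_0,\dots,Q_e)$ is a generic zero over $F$ of an irreducible polynomial $G=\sum_\alpha G_\alpha Z^\alpha$ with $G_\alpha\in k[y,\eta]$. Bézout's theorem, applied to the map $(y,Q)$ over $k(\eta)$, lets us take $\deg_yG\le CN^d$.

The constant term $G_0$ is nonzero. To see this, let $G^*$ be the relation among the $Q_j-\eta_{j1}$. Its coefficients do not involve the $\eta_{j1}$, and we may take $G(Z)=G^*(Z_0-\eta_{01},\dots,Z_e-\eta_{e1})$.

Let $b_t$ be the monomial valuation of $F$ with weight $v(y_i)+t_i$ on $y_i$ and weight $-v(P_i)$ on $\eta_{ji}$. Extend $v$ to $K(\eta)$ monomially, with the same weights on $\eta$. This extension restricts to $b_0$ on $F$, and $v(Q_j)=0$.

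Since $G(Q)=0$, some $\alpha\ne0$ satisfies $b_0(G_\alpha)\le b_0(G_0)$. The bounds on $t$ and on $\deg_yG$ then give
$$b_t(G_\alpha)\le b_t(G_0)+1/N.$$

Adjoin indeterminates $c_0,\dots,c_e$ of weight $0$, and extend $b_t$ to an algebraic closure of $F(c)$. Write
$$G(c_0X,\dots,c_eX)=G_0\prod_l(1-X/X_l).$$
The coefficient of $X^{|\alpha|}$ has value at most $b_t(G_0)+1/N$. Therefore some root $X_l$ has value at least $-1/N$.

The point $(c_0X_l,\dots,c_eX_l)$ is a zero of $G$ of transcendence degree $e$ over $F$, so it is a generic zero. Transport its valuation to $F(Q)$, and extend it to the finite extension $K(\eta)$. We obtain a real valuation $w$ extending $b_t$, with $w(Q_j)\ge-1/N$ for all $j$.

Suppose that $\min_i(w(P_i)-v(P_i))<-1/N$, and let $I$ be the set of minimising indices. Then
$$\sum_{i\in I}\operatorname{in}_w(\eta_{ji})\operatorname{in}_w(P_i)=0\qquad(0\le j\le e).$$
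So the domain $(\operatorname{gr}_wK)[\operatorname{in}_w\eta]$ has transcendence degree at most $d+(e+1)(s-1)$. But the initial forms of $y$ and $\eta$ are algebraically independent, and their number is
$$p+(e+1)s=d+1+(e+1)(s-1).$$
This contradiction completes Step 1.

**Step 2: we pass to all degrees.**

Let $P\in k[x]$ have degree $q\ge1$ and divisor $B$ on $\mathbb P^d$. Let $\mathcal J$ be the multiplier ideal of $\frac NqB$. We use two standard facts.

- By Nadel vanishing and Castelnuovo–Mumford regularity, $\mathcal J\otimes\mathcal O(N)$ is globally generated [L, Proposition 9.4.26].
- By subadditivity, $\mathcal O(-NB)\subset\mathcal J^q$ [DEL; L, Theorem 9.5.20].

So $\mathcal J$ is generated by polynomials $h_l$ of degree at most $N$, and
$$N\,w(P)\ge q\min_lw(h_l).\tag{6}$$

Let $\pi:Y\to\mathbb P^d$ be a model adapted to $P$, and let $\partial$ be the toric boundary of $\mathbb P^d$. View $h_l$ as a section of $\mathcal O(N)$. The definition of $\mathcal J$ gives
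$$\pi^*\operatorname{div}h_l\ge\tfrac Nq\,\pi^*B-(K_{Y/\mathbb P^d}+D).$$
Here $K_{Y/\mathbb P^d}+D=(\operatorname{div}_Y\omega+D)+\pi^*\partial$. By Lemma 5(2),
$$v(h_l)\ge\tfrac Nq\,v(P)-A(v)-v(\partial).\tag{7}$$
Combining (6), Step 1 and (7), we get
$$w(P)\ge v(P)-\frac qN\bigl(A(v)+v(\partial)+1\bigr).$$

For a Laurent polynomial $P$, apply this to $(x_1\cdots x_d)^{\deg P}P$, and use $w(x_i^{-1})\ge v(x_i^{-1})-1/N$ from Step 1. ∎

Now let $v$ be the eigenvaluation of Proposition 8(3). Put $\Gamma=\mathbb Q\Gamma_v$, a nonzero finite-dimensional vector space over $\mathbb Q(\lambda)$.

Choose $y_1,\dots,y_p\in k[x]$ whose initial forms are a transcendence basis of $\operatorname{gr}_vK$. Every initial form satisfies a homogeneous algebraic relation over them, so the values $v(y_i)$ span $\Gamma$ over $\mathbb Q$.

For $\tau\in\operatorname{Hom}_{\mathbb Q}(\Gamma,\mathbb R)$, write
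$$\gamma^\tau=\gamma+\tau(\gamma),\qquad(U\tau)(\gamma)=\lambda^{-1}\tau(\lambda\gamma).$$
Call $w\in\mathcal V$ a *$\tau$-deformation* if it is monomial in $y$ with weights $v(y_i)^\tau$.

**Lemma 10.** There are $\varepsilon>0$ and a finite set $\Theta\subset R\setminus0$ with the following property. Suppose that $|\tau|<\varepsilon$, that $w$ is a $\tau$-deformation, and that $w(\theta)>v(\theta)-\varepsilon$ for all $\theta\in\Theta$. Then $\lambda^{-1}f_*w$ is a $U\tau$-deformation.

*Proof.* Put $z_i=\sigma y_i\in R$. Since $f_*v=\lambda v$, the forms $\operatorname{in}_vz_i$ are algebraically independent.

Grade a polynomial ring $k[\mathsf Y,\mathsf Z]$ by the weights $v(y_i)$ and $v(z_i)$. Let $I$ be the homogeneous prime ideal of relations among $\operatorname{in}_vy$ and $\operatorname{in}_vz$. The quotient by $I$ has dimension $p$.

Choose finitely many homogeneous generators $h$ of $I$. Include, for each $i$, one of the form
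$$h_i=\sum_{l=0}^na_l(\mathsf Y)\,\mathsf Z_i^l,\qquad n\ge1,\quad a_0a_n\ne0.$$
Let $\Theta$ consist of the nonzero elements $h(y,z)$. We have $v(h(y,z))>\operatorname{wt}h$. So, for small $\varepsilon$, the hypotheses imply
$$w(h(y,z))>(\operatorname{wt}h)^\tau\quad\text{for every generator }h.\tag{8}$$

Since $w$ is monomial in $y$, each nonzero term $a_l(y)z_i^l$ has value
$$(\operatorname{wt}h_i)^\tau+l\,\bigl(w(z_i)-v(z_i)^\tau\bigr).$$
If $w(z_i)\ne v(z_i)^\tau$, a single term has least value, and this value is at most $(\operatorname{wt}h_i)^\tau$. That contradicts (8). Hence $w(z_i)=v(z_i)^\tau$.

Now (8) says that $k[\operatorname{in}_wy,\operatorname{in}_wz]$ is a quotient of the domain $k[\mathsf Y,\mathsf Z]/I$. It has dimension at least $p$, so the quotient map is an isomorphism. Thus the $\operatorname{in}_wz_i$ are algebraically independent. In other words, $f_*w$ is monomial in $y$, with weights $(\lambda v(y_i))^\tau$. ∎

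**Proposition 11.** In Case A, $\lambda$ is a weak Perron number.

*Proof.* The eigenvalues of $U$ are the numbers $\lambda'/\lambda$, where $\lambda'$ runs through the conjugates of $\lambda$. Suppose that one of them has modulus $\beta>1$. Then there is a $U$-invariant real line or plane on which $U$ multiplies some norm by $\beta$.

In this subspace choose $\tau\ne0$ so small that $|U^{-j}\tau|<\varepsilon$ for all $j\ge0$. After changing its sign if necessary, $\tau(v(y_i))<0$ for some $i$.

Let $n$ be large. Apply Lemma 9 with $N$ of the order of $\beta^{n/(d+1)}$. We get a $U^{-n}\tau$-deformation $w$ such that
$$w(P)\ge v(P)-C\beta^{-n/(d+1)}\deg P\qquad(P\in S\setminus0).$$
Put $w_j=\lambda^{-j}f_*^jw$. For $\theta\in\Theta\cup\{y_i\}$ and $0\le j\le n$, estimate (1) gives
$$w_j(\theta)\ge v(\theta)-C\beta^{-n/(d+1)}\,\delta_j\lambda^{-j}.\tag{9}$$
Since $\delta_j\lambda^{-j}$ is subexponential, the error term tends to $0$ as $n\to\infty$, uniformly in $j\le n$.

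So for large $n$, Lemma 10 applies at every step, and $w_j$ is a $U^{j-n}\tau$-deformation. In particular,
$$w_n(y_i)=v(y_i)+\tau(v(y_i)).$$
This contradicts (9) for large $n$. ∎

## 6. Case B

We first recall the intersection theory we need.

For a finite set $V\subset K^*$, let $[V]$ be the pullback of $\mathcal O(1)$ under the map defined by $V$. It is a nef class on any sufficiently high model. Write $\alpha\preceq\beta$ if $\beta-\alpha$ is pseudo-effective. This order is preserved by pullback, and intersection numbers of nef classes are monotone for it. If $V$ lies in the linear span of $V'$, then $[V]\preceq[V']$.

For a lattice polytope $\Pi$, let $[\Pi]$ be the class defined by its monomials. Then $[\Pi]^d=d!\operatorname{vol}\Pi$.

Put $H=[\{1,x_1,\dots,x_d\}]$ and $H_n=\sigma^nH$. The higher dynamical degrees are
$$\lambda_j(f)=\lim_n\,(H_n^j\cdot H^{d-j})^{1/n}.$$
They satisfy $\lambda_j\le\lambda_1^j$, and $\lambda_d$ is the topological degree. We use two known results.

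- **Siu's inequality** [L, Theorem 2.2.15]. If $\alpha,\beta$ are nef and $\alpha^d>0$, then
$$\beta\preceq d\,\frac{\beta\cdot\alpha^{d-1}}{\alpha^d}\,\alpha.$$
- **The product formula** [DN; Tr; AX, Theorem B]. If $f$ preserves a fibration and induces $f'$ on the base, then
$$\lambda_q(f)=\max_j\lambda_j(f')\,\lambda^{\rm rel}_{q-j}.$$
Here $\lambda_s^{\rm rel}$ is the exponential growth rate of $H_n^s\cdot H^{\dim F-s}\cdot F$, for a general fibre $F$.

**Proposition 12.** In Case B, $\lambda$ is the spectral radius of an integer matrix of size at most $d$.

*Proof.* By Lemma 6, $E$ is a linear subspace of some codimension $q\ge1$, and $\Omega$ is homotopy equivalent to $S^{q-1}$. Every iterate of $f_*$ acts on its reduced homology by a nonzero scalar.

Let $\pi:\mathbb R^d\to E^\perp$ be the orthogonal projection, and put $F_n(a)=\operatorname{trop}(f_*^nv_a)$. The map $\pi F_n$ has nonzero degree on $E^\perp\setminus0$. It is positively homogeneous, so it maps $E^\perp$ onto $E^\perp$.

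A basis of $E$ and its negative consist of slow vectors. So there is $\nu\in[1,\lambda)$ with
$$L_n(e)\le C\nu^n|e|\qquad(e\in E).\tag{10}$$
Thus every exponent of $\sigma^nx_i$ lies within distance $C\nu^n$ of $E^\perp$.

**Step 1: $H_n^q\cdot H^{d-q}\ge c\,\lambda^{qn}$ for some $c>0$.**

Fix $n\ge1$ and $\mu\in(\nu,\lambda)$, and put $N_l=\sum_{j=0}^l\mu^{-j}L_j$. By (10), $N_l(e)\le C|e|$ on $E$, uniformly in $l$. On the unit sphere of $E^\perp$, the continuous functions $N_l$ increase pointwise to infinity. By compactness, they do so uniformly.

For $a$ on this sphere, (2) and sublinearity give
$$N_l(\pi F_na)\ge N_l(F_na)-C|F_na|\ge\mu^n\bigl(N_l(a)-N_{n-1}(a)\bigr)-C|F_na|.$$
So for large $l$ we have $N_l\circ\pi F_n\ge\frac12\mu^nN_l$ on $E^\perp$.

Consider the convex body $B=\{a\in E^\perp:N_l(a)\le1\}$. Surjectivity gives $\pi F_n(B)\supset\frac12\mu^nB$. Comparing volumes, some linear piece of $\pi F_n|_{E^\perp}$ has determinant of modulus at least $(\mu^n/2)^q$.

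By the Cauchy–Binet formula, some linear piece of $F_n$ has a $q\times q$ minor of modulus $m\ge c\mu^{qn}$, where $c$ depends only on $d$. Let $I$ be its set of rows and $I'$ its set of columns. In the domain of this piece, choose $a$ with $\mathbb Q$-independent coordinates.

Let $K'$ be the field generated by the $\sigma^nx_i$ for $i\in I$ and the $x_j$ for $j\notin I'$. The $v_a$-values of these $d$ functions are independent and generate a subgroup of index $m$ in $\Gamma_{v_a}$. This subgroup is the value group of $K'$. Hence
$$m\le[K:K']\le H_n^q\cdot H^{d-q}.$$
The second inequality holds because $[K:K']$ is the intersection number of the $d$ pencils defined by these functions. Now let $\mu\to\lambda$.

**Step 2: the shape of $f$.**

Fix a large constant $C_0$. Let $\Pi_n$ be the convex hull of the lattice points $m$ with $|m|\le C_0\delta_n$ and $\operatorname{dist}(m,E^\perp)\le C_0\nu^n$. Then
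$$H_n,\ H_{n+1},\ \nu^nH\preceq[\Pi_n],\qquad[\Pi_n]^d\le C\delta_n^q\,\nu^{n(d-q)}.$$

The nef class $\alpha_n=H_n+\nu^nH$ satisfies $\alpha_n\preceq2[\Pi_n]$. By Step 1, $\alpha_n^d\ge c\lambda^{qn}\nu^{n(d-q)}$. Siu's inequality therefore gives $[\Pi_n]\preceq e^{o(n)}\alpha_n$. Pull this back by $f$ and use $H_1\preceq(\deg f)H$. We obtain
$$\sigma[\Pi_n]\preceq e^{o(n)}[\Pi_n].\tag{11}$$

For a lattice point $m\in\Pi_n$, write $\sigma(x^m)=P_+/P_-$ with $P_\pm$ co-prime in $S$. Let $\Delta_m$ be the convex hull of their two Newton polytopes. By (11), $[\{P_+,P_-\}]\preceq e^{o(n)}[\Pi_n]$.

For a polytope $\Delta$, let $\operatorname{wd}_e\Delta$ be the length of the interval $\langle e,\Delta\rangle$. For a primitive $e\in\mathbb Z^d$, consider a general translate of the one-parameter subgroup with direction $e$. It avoids $\{P_+=P_-=0\}$. So the classes $[\{P_+,P_-\}]$ and $[\Pi_n]$ have degrees $\operatorname{wd}_e\Delta_m$ and $\operatorname{wd}_e\Pi_n$ on its closure.

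These curves cover $T$, so they meet pseudo-effective classes nonnegatively. Hence
$$\operatorname{wd}_e\Delta_m\le e^{o(n)}\operatorname{wd}_e\Pi_n,$$
with a factor independent of $e$ and $m$. By homogeneity and continuity, this holds for all $e\in\mathbb R^d$. For fixed $e\in E$, it gives $\operatorname{wd}_e\Delta_m=o(\delta_n)$.

Now factor
$$\sigma x_i=c_i\,x^{M_i}\prod_PP^{\,b_{P,i}}.$$
Here the $P$ are non-associate primes of $S$, each normalised to have a nonzero constant term. Let $M$ be the integer matrix with rows $M_i$, and put $b_P=(b_{P,i})_i\in\mathbb Z^d$. Up to a constant,
$$\sigma(x^m)=x^{M^{T}m}\prod_PP^{\langle m,b_P\rangle}.$$
Newton polytopes add under multiplication. So both $|\langle m,Me\rangle|$ and $|\langle m,b_P\rangle|\operatorname{wd}_e(\operatorname{Newt}P)$ are at most $\operatorname{wd}_e\Delta_m$.

Take a unit vector $u\in E^\perp$, and let $m$ be a lattice point nearest to $\delta_nu$. Divide by $\delta_n$ and let $n\to\infty$. As $u\in E^\perp$ and $e\in E$ are arbitrary, we conclude that
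$$ME\subset E,\quad\text{and for each }P,\ \text{either }b_P\in E\text{ or }\operatorname{Newt}P\subset E^\perp.\tag{12}$$

**Step 3: conclusion.** Put $\Lambda=\mathbb Z^d\cap E^\perp$.

*Suppose that $\Lambda=0$.* Each $P$ has a nonzero exponent, so (12) gives $b_P\in E$ for all $P$. Let $E_0$ be the real span of $E\cap\mathbb Z^d$. It is $M$-stable. For every $v\in\mathcal V$,
$$\operatorname{trop}f_*v=M\operatorname{trop}v+\sum_Pv(P)\,b_P\equiv M\operatorname{trop}v\pmod{E_0}.$$
Hence $F_n(a)\equiv M^na\pmod{E_0}$.

Let $\rho$ be the spectral radius of $M$ on the lattice $\mathbb Z^d/(E\cap\mathbb Z^d)$. Since $|F_na|\le C\delta_n|a|$, we have $\rho\le\lambda$. Conversely, (2), (3) and (10) give
$$L_{2n}(a)\le L_n(F_na)\le\delta_n|\pi M^na|+C\nu^n\delta_n|a|.$$
By (3), this implies $\lambda^2\le\lambda\max(\rho,\nu)$. Therefore $\rho=\lambda$.

*Suppose that $\Lambda$ has rank $r>0$.* By (12), $\sigma$ preserves the field generated by the $x^m$ with $m\in\Lambda$. So $f$ induces a dominant map $f'$ on an $r$-dimensional quotient torus.

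On a fibre, the exponents of $\sigma^nx_i$ lie in the image of $\Pi_n$ in $\mathbb R^d/\mathbb R\Lambda$. This image lies in a box with $q-r$ sides of length $O(\delta_n)$ and all other sides of length $O(\nu^n)$. Bounding intersection numbers by mixed volumes, we get $\lambda_s^{\rm rel}\le\lambda^s$, with strict inequality if $s>q-r$.

We also have $\lambda_j(f')\le\lambda^j$ for all $j$, and $\lambda_q(f)=\lambda^q$ by Step 1. So the maximum in the product formula must be attained at $j=r$, and $\lambda_r(f')=\lambda^r$. Thus $\lambda^r$ is the topological degree of $f'$, which is an integer. Hence $\lambda$ is the spectral radius of the companion matrix of $X^r-\lambda^r$. ∎

## 7. Proofs of Theorems 1 and 2

Both theorems are trivial if $\lambda=1$, so assume $\lambda>1$.

**Proof of Theorem 1.** In Case A, Propositions 8 and 11 show that $\lambda$ is the spectral radius of the companion matrix of its minimal polynomial. This integer matrix has size at most $d$. In Case B, use Proposition 12. In either case, add an identity block to reach size $d$.

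Finally, $\lambda^2=\beta\bar\beta$ for some eigenvalue $\beta$ of the matrix. So $\lambda$ is an algebraic integer, and the square of each of its conjugates is a product of two eigenvalues. Hence $\lambda$ is a weak Perron number. ∎

**Proof of Theorem 2.** Polynomial maps fall under Case A, which gives the first statement.

Suppose that $f$ is an automorphism and that $\lambda$ has degree $d$. By Proposition 8(1), there are a model and $v\in\Sigma\setminus0$ with $r_Yf_*v=\lambda v$. Since $\lambda\Gamma_v\subset\Gamma_v$, the group $\Gamma_v$ has rank $d$. So $v$ is centred at a point where $d$ components of $D$ meet, and their local equations $y_1,\dots,y_d$ have $\mathbb Q$-independent weights.

The valuation $f_*v$ has the same centre and takes the independent values $\lambda v(y_j)$ on these parameters. It is therefore monomial in them, so $f_*v=\lambda v$.

Put $X=x_1\cdots x_d$. The Jacobian determinant of $f$ is constant, so $J$ is a constant multiple of $X/\sigma X$. Lemma 5(1) gives
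$$\lambda A(v)=A(v)+(1-\lambda)v(X).$$
Hence $A(v)+v(X)=0$.

Write $dx_1\wedge\dots\wedge dx_d=h\,d\log y$. By Lemma 5(2), $v(h)=A(v)+v(X)=0$. The function $h$ is a local unit times a Laurent monomial in $y$, and the weights are independent. So $h$ is a unit, and its expansion in $y$ has a nonzero constant term.

But $dx_1\wedge\dots\wedge dx_d=d(x_1\,dx_2\wedge\dots\wedge dx_d)$. Therefore $h=\sum_jy_j\,\partial h_j/\partial y_j$ for some $h_j\in k[[y]][(y_1\cdots y_d)^{-1}]$. Such a sum has zero constant term, a contradiction. ∎

## 8. Confinement and co-primeness

Let $f$ be birational, and let $\mathcal P$ be the set of valuations $\operatorname{ord}_P$ for primes $P$ of $S$. Then $f^n$ maps $\{P=0\}$ birationally onto a hypersurface of $T$ exactly when $f_*^n\operatorname{ord}_P\in\mathcal P$.

**Proof of Theorem 3(1).** We use a Cox ring construction.

Let $W$ be the set of valuations outside $\mathcal P$ that occur in forward orbits of elements of $\mathcal P$. Then $|W|\le\ell(f)$, and $f_*$ maps $\mathcal Z=\mathcal P\cup W$ injectively into itself.

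Let $\operatorname{Div}$ be the group of finitely supported functions $\mathcal Z\to\mathbb Z$. Put $\operatorname{div}\varphi=(z(\varphi))_{z\in\mathcal Z}$ and $\sigma D=D\circ f_*$. The map $\sigma$ on $\operatorname{Div}$ is surjective, preserves effective divisors, and commutes with $\operatorname{div}$.

Since $S$ is factorial, the group $\operatorname{Cl}=\operatorname{Div}/\operatorname{div}K^*$ is generated by the classes $[w]$ with $w\in W$. So $\sigma$ induces a surjective endomorphism of a finitely generated abelian group, hence an automorphism.

Choose $e\ge1$ such that $e\operatorname{Cl}$ is free. Choose divisors $D_1,\dots,D_s$ supported on $W$ whose classes form a basis of $e\operatorname{Cl}$. Then $s\le|W|$, and
$$\sigma D_i=\operatorname{div}g_i+\sum_jB_{ij}D_j,\qquad g_i\in K^*,\quad B\in GL_s(\mathbb Z).$$
Extend $\sigma$ to an automorphism of $K(t_1,\dots,t_s)$ by $\sigma t_i=g_i\prod_jt_j^{B_{ij}}$. This defines $\hat f$.

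Put $\operatorname{div}(\varphi t^b)=\operatorname{div}\varphi+\sum_ib_iD_i$. This extension of $\operatorname{div}$ still commutes with $\sigma$. If $\operatorname{div}(\varphi t^b)\ge0$, then $\varphi\in S$. Consequently, all iterates of a monomial $x^at^b$ with effective divisor are Laurent polynomials in $(x,t)$.

The divisor $e\sum_{w\in W}[w]$ equals $\operatorname{div}(\varphi t^b)$ for some $\varphi$ and $b$, and $\varphi$ must be a unit of $S$. So the cone of exponents $(a,b)$ with effective divisor has nonempty interior. It therefore contains a basis of $\mathbb Z^{d+s}$. In the corresponding monomial coordinates, $\hat f$ has the Laurent property and each $x_i$ is a Laurent monomial.

The product formula gives $\lambda(\hat f)=\max(\lambda(f),\rho(B))$, where $\rho$ denotes the spectral radius. It remains to show that $\rho(B)\le\lambda(f)$.

For $w\in W$, choose $\varphi$ with $w(\varphi)>0$. Then
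$$0\le\sigma^n[w]\le\max(0,\operatorname{div}\sigma^n\varphi).$$
Write $\sigma^n\varphi=P_n/Q_n$ with polynomials of degree $O(\deg f^n)$. On $\mathcal P$, the divisor $\sigma^n[w]$ agrees with the divisor of some polynomial factor $P_n'$ of $P_n$. So $\sigma^n[w]-\operatorname{div}P_n'$ is supported on $W$.

By Lemma 5(1) and (2), $A$ is finite on $W$. By Lemma 5(3), the coefficients of this divisor are therefore $O(\deg f^n)$. Hence $\rho(B)\le\lambda(f)$. ∎

**Proof of Theorem 3(2).** Write the invariant form as $x^{c'}\omega$. By Lemma 5(1), the quantity $A(v)+v(x^{c'})$ is invariant under $f_*$. By Lemma 5(2), it equals $1$ on $\mathcal P$.

Put $v_n=f_*^n\operatorname{ord}_P$, a valuation with value group $\mathbb Z$. Co-primeness gives $\operatorname{trop}v_n=0$ for all large $n$. For such $n$, the valuation $v_n$ has a centre on $T$, and $A(v_n)=1$.

Suppose this centre had codimension at least two. Choose étale coordinates $y$ there, with $y_1$ and $y_2$ vanishing on it. Then $A(v_n)\ge v_n(y_1)+v_n(y_2)\ge2$, which is false. So the centre is a hypersurface, and $v_n\in\mathcal P$. ∎

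**Proof of Theorem 3(3).** Suppose a prime $P$ occurs in components of both $f^m$ and $f^n$. Then $f_*^m\operatorname{ord}_P$ and $f_*^n\operatorname{ord}_P$ both lie in the finite set $W$. By hypothesis no element of $W$ is periodic, so this pair of elements determines $n-m$. Hence $|n-m|$ is bounded. ∎

**Proof of Corollary 4.** There are only finitely many monic integer polynomials of a given degree with all roots in a given disc, and they can be listed. With Theorem 1, this proves the finiteness statement. It also gives an explicit finite list of candidates for $\lambda(f)\le\deg f$.

For a confining map, first compute $\ell(f)$, and then use Theorem 3(1) to obtain the list. To compute $\ell(f)$, it suffices to follow the finitely many hypersurfaces on which $J$ or some $\sigma x_i$ has a zero or a pole, until each returns to a hypersurface of $T$.

Xie's algorithm [X] approximates $\lambda(f)$ to any prescribed precision. It therefore identifies the correct candidate. ∎

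**Scope.** The results concern the first dynamical degree in characteristic zero. The proof uses the torus in Lemma 6 and in §6, so it does not cover endomorphisms of arbitrary affine varieties.
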